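\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\trace}{Trace}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ve}{\varepsilon}
\newcommand{\n}{\mathbf{n}}

\title[The NS equations with a measurable constitutive law]{Inverse boundary value
problem for the Navier-Stokes equations with a measurable constitutive law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in two and three dimensions the Cauchy data of the stationary
Navier-Stokes equations determine the entire constitutive law of an incompressible
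fluid. The law may be anisotropic, nonlinear in the strain rate, and merely measurable
in space. In particular, bounded measurable viscosities and viscosity tensors are
uniquely determined. For these linear laws arbitrarily slow flows suffice, while fast
flows give H\"older stability and, in the isotropic case, an explicit reconstruction
formula. The proofs use the inertia of the fluid and do not pass through the inverse
problem for the Stokes equations.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$, $n=2$ or $3$, be a bounded connected open set with Lipschitz
boundary and outer unit normal $\n$. The velocity $u$ and the pressure $p$ of a steady
incompressible flow of unit density obey
\begin{equation}\label{ns}
\left\{
\begin{array}{cl}
\diver\sigma(u,p)-(u\cdot\nabla)u=0 & \hbox{in $\Omega$},\\
\diver u=0 & \hbox{in $\Omega$},
\end{array}
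\right.
\end{equation}
with the stress $\sigma(u,p)=S(x,\ve(u))-pI_n$ and the strain rate
$\ve(u)=(\nabla u+(\nabla u)^T)/2$. The strain rate takes values in the space $\Sy$ of
real symmetric trace-free matrices, with inner product $A:B=\trace(AB^T)$. The map
$S:\Omega\times\Sy\to\Sy$ is the constitutive law of the fluid.

We work in the classical setting of the monotone existence theory \cite{Lions}. Fix
$3n/(n+2)<q<\infty$. We call $S$ \emph{admissible} if it is measurable in $x$ and
continuous in $A$, and if for some $c,C>0$ and all $x,A,B$,
\begin{equation}\label{adm}
\begin{gathered}
S(x,0)=0,\qquad (S(x,A)-S(x,B)):(A-B)\ge0,\\
S(x,A):A\ge c|A|^q-C,\qquad |S(x,A)|\le C(1+|A|)^{q-1}.
\end{gathered}
\end{equation}
The basic example is $S=2\mu(x)A$ with $q=2$, where the viscosity $\mu$ is measurable and
lies between two positive constants. More generally, $S=M(x)A$ is admissible for every
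\emph{viscosity tensor} $M$. By this we mean a measurable family of linear maps of $\Sy$,
not necessarily symmetric, such that for some $m>0$
\begin{equation}\label{ell}
M(x)A:A\ge m|A|^2,\qquad |M(x)A|\le m^{-1}|A|.
\end{equation}
In blood or in a polymer solution the viscosity also changes with the strain rate. The
power laws $S=2\mu(x)|A|^{q-2}A$ are admissible, and so are the Carreau laws with positive
viscosity at infinite shear, all of whose parameters may depend on $x$.

For a weak solution $(u,p)\in W^{1,q}(\Omega)\times L^{q'}(\Omega)$ of \eqref{ns}, where
$q'=q/(q-1)$, the Cauchy force $\sigma(u,p)\n$ is defined by Green's formula
\begin{equation}\label{green}
\langle\sigma(u,p)\n,\varphi\rangle=\int_\Omega\big(\sigma(u,p):\ve(\varphi)
+(u\cdot\nabla)u\cdot\varphi\big)\,dx,\qquad\varphi\in W^{1,q}(\Omega).
\end{equation}
The right side depends on $\varphi$ only through its trace. The boundary measurements form
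the set of Cauchy data
\[
C_S=\left\{(u,\sigma(u,p)\n)|_{\partial\Omega}:\ (u,p)\ \text{is a weak solution of \eqref{ns}}\right\}.
\]
This definition does not require the Dirichlet problem to be uniquely solvable. Our main
theorem says that $C_S$ determines $S$.

\begin{theorem}\label{main}
Let $\Omega$ be a bounded Lipschitz domain in $\R^2$ or $\R^3$, and let $S_1$ and $S_2$ be
admissible. If $C_{S_1}=C_{S_2}$, then $S_1(x,A)=S_2(x,A)$ for almost every $x\in\Omega$
and all $A\in\Sy$. In particular, the Cauchy data determine a bounded measurable viscosity
or viscosity tensor.
\end{theorem}

Nothing is assumed about the boundary values of the laws or the topology of $\Omega$, and
no change of variables appears in the conclusion. The normalization $S(x,0)=0$ cannot be
dropped. Indeed, if $\Sigma\in C_0^\infty(\Omega)$ is a symmetric matrix field with
$\diver\Sigma=0$, then adding the trace-free part of $\Sigma$ to $S$ only changes the
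pressure inside $\Omega$.

For a linear law $S=M(x)A$ much less data is needed. Given a nonempty open set
$\Gamma\subset\partial\Omega$ and $\eta>0$, let $C_M^{\Gamma,\eta}$ be the set of pairs
$(u|_{\partial\Omega},\sigma(u,p)\n|_\Gamma)$, where $(u,p)$ solves \eqref{ns}, the trace
of $u$ is supported in $\Gamma$, and $\|u\|_{H^{1/2}(\partial\Omega)}<\eta$.

\begin{theorem}\label{small}
Let $M_1$ and $M_2$ be viscosity tensors such that
$C_{M_1}^{\Gamma,\eta}=C_{M_2}^{\Gamma,\eta}$ for some $\eta>0$. Assume one of the following:
\begin{itemize}
\item[(a)] $\Gamma=\partial\Omega$;
\item[(b)] $\Gamma$ is arbitrary and $M_1=M_2=2\mu_0\,\mathrm{Id}$ in
$\Omega\setminus\overline D$, where $\mu_0>0$ is a constant and $D\Subset\Omega$ is a
Lipschitz domain with $\Omega\setminus\overline D$ connected.
\end{itemize}
Then $M_1=M_2$ almost everywhere in $\Omega$.
\end{theorem}

To state the quantitative result we describe the flows that are used. For a unit vector
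$\theta$ put $\partial_\theta=\theta\cdot\nabla$ and
\begin{equation}\label{W}
\cW_\theta=\{w\in C^\infty(\R^n;\R^n):\ \diver w=0,\ \partial_\theta w\ \text{is a gradient}\}.
\end{equation}
This space contains the solenoidal fields that are constant along $\theta$, and the
gradients of harmonic functions. We prescribe the boundary velocity $\lambda\theta+w$ with
$w\in\cW_\theta$, which is a perturbation of a uniform stream of speed $\lambda$. For
tensors satisfying \eqref{ell} there is $\delta=\delta(\Omega,m)>0$ such that this
Dirichlet problem has exactly one solution $u$ whenever $\|w\|_{H^1(\Omega)}\le\delta$,
whatever the value of $\lambda$ (Lemma~\ref{well}). Denote its Cauchy force by
$f_M(\lambda\theta+w)$. It is defined up to a constant multiple of $\n$. We set
\[
d_\lambda(M_1,M_2)=\sup\|f_{M_1}(\lambda\theta+w)-f_{M_2}(\lambda\theta+w)\|_{H^{-1/2}(\partial\Omega)/\R\n},
\]
the supremum being over all $\theta$ and all $w\in\cW_\theta$ with
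$\|w\|_{H^1(\Omega)}\le\delta$.

\begin{theorem}\label{stab}
{\rm(a)} Let $M=2\mu\,\mathrm{Id}$ satisfy \eqref{ell}. For $\xi\in\R^n\setminus\{0\}$ put
$\omega=\xi/|\xi|$, choose a unit vector $\theta\perp\xi$, and fix a small $t>0$. Then
\begin{equation}\label{rec}
\int_\Omega\mu(x)e^{-i\xi\cdot x}dx=\frac{i}{t|\xi|}\lim_{\lambda\to\infty}
\big\langle f_M\big((\lambda+t\,x\cdot\omega)\theta\big),\,e^{-i\xi\cdot x}\theta\big\rangle.
\end{equation}
{\rm(b)} Let $\partial\Omega$ be smooth and $0<s<1/2$. If $M_1,M_2$ satisfy \eqref{ell}
and $\|M_j\|_{H^s(\Omega)}\le K$, then for all $\lambda\ge1$
\begin{equation}\label{holder}
\|M_1-M_2\|_{L^2(\Omega)}\le C\big(d_\lambda(M_1,M_2)+\lambda^{-s/8}\big)^{s/(s+5)},
\end{equation}
where $C$ depends only on $\Omega,m,s,K$.
\end{theorem}

Thus a measurement error $d\le1$ at the speed $\lambda=d^{-8/s}$ causes an error
$O(d^{s/(s+5)})$ in the tensor. The a priori bound in (b) allows jump discontinuities.

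Earlier uniqueness theorems for this problem concern the law $S=2\mu(x)A$. For
sufficiently smooth $\mu$ in three dimensions they were proved by Heck, Li and Wang
\cite{HLW} for the Stokes equations and by Li and Wang \cite{LW} for the Navier-Stokes
equations. The planar case is due to Imanuvilov and Yamamoto \cite{IY} and, with the Cauchy
force as the measurement, to Lai, Uhlmann and Wang \cite{LUW}. The last paper assumes that
$\Omega$ is smooth and simply connected, and that $\mu\in C^3(\overline\Omega)$ is known to
first order on $\partial\Omega$. For boundary determination see \cite{Liu,JWWY}. Jia, Wu,
Wu and Yang \cite{JWWY} also treat the Stokes equations when $\mu$ is $C^8$ in an unknown
inclusion and constant outside it. For the time-dependent equations, Kian, Oksanen and Zhao
\cite{KOZ} recover a smooth Riemannian manifold from interior measurements. We know of no
earlier global uniqueness theorem for \eqref{ns} with a measurable viscosity, a general
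viscosity tensor, or a spatially varying nonlinear law.

It is useful to compare with Calder\'on's problem \cite{C}. Bounded measurable scalar
conductivities are determined in the plane by the theorem of Astala and P\"aiv\"arinta
\cite{AP}, while a counterexample in three dimensions has recently been announced
\cite{OA}. Anisotropic conductivities can at best be determined up to a diffeomorphism,
and the stability is at best logarithmic \cite{Ma}. Theorems~\ref{main} and \ref{stab}
show that the Navier-Stokes equations are free of these obstructions.

In \cite{LW,LUW} the convective term is removed by linearizing at the state of rest,
following Isakov \cite{Is93}. Here that term is the main tool, and accordingly our results
say nothing about the Stokes equations. A uniform stream $\lambda\theta$ solves \eqref{ns}
for every law. When $\lambda$ is large, it carries a perturbation $w\in\cW_\theta$ through
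$\Omega$ before the viscous forces can deform it. The interior strain rate then tends to
$\ve(w)$, which does not depend on the unknown law, and the Cauchy forces yield
\begin{equation}\label{moments}
\int_\Omega S(x,\ve(w)):\ve(v)\,dx,\qquad w,v\in\cW_\theta.
\end{equation}
These quantities are linear in $S$, and we prove that they determine it. Neither complex
geometrical optics solutions nor unique continuation for the unknown medium are needed.

Several ingredients have precedents for other equations. Nonlinearity was used as a tool in
\cite{KLU}, linearization at a family of constant solutions in \cite{Sun}, and large
boundary data in \cite{Lin}, among other works. That a large solenoidal drift forces weak
limits to be constant along streamlines is familiar from \cite{BHN}. Estimate
\eqref{holder} is analogous to increasing stability at high frequency \cite{Is11}, and
\eqref{moments} plays the role of Calder\'on's linearized identity. The proof of
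Theorem~\ref{small}(b) is a nonlinear version of the Runge argument of Ammari and Uhlmann
\cite{AU}.

In Section~\ref{sec2} we pass from the Cauchy data to the integrals \eqref{moments}.
Section~\ref{sec3} shows that these determine the law and completes the proof of
Theorem~\ref{main}. Theorems~\ref{small} and \ref{stab} are proved in
Sections~\ref{sec4} and \ref{sec5}.

\section{Boundary data of fast flows}\label{sec2}

In this section we construct solutions close to $\lambda\theta+w$ and compute the limit
of their Cauchy forces. Let
\[
W=\{u\in W^{1,q}(\Omega;\R^n):\diver u=0\},\qquad V=W\cap W_0^{1,q}(\Omega;\R^n).
\]
We write $\|\cdot\|$ for the norm of $W^{1,q}(\Omega)$, and
\[
(u,v)=\int_\Omega u\cdot v\,dx,\qquad b(u,v,\varphi)=((u\cdot\nabla)v,\varphi).
\]
The smooth compactly supported solenoidal fields are dense in $V$, and a functional on
$W_0^{1,q}$ that vanishes on $V$ is the gradient of an $L^{q'}$ function
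\cite[Chapter III]{Ga}. Korn's inequality gives $\|r\|\le C\|\ve(r)\|_{L^q}$ on $V$.

The condition $q>3n/(n+2)$ makes the embedding $W^{1,q}(\Omega)\subset L^{2q'}(\Omega)$
compact, and
\[
|b(u,v,\varphi)|\le\|u\|_{L^{2q'}}\|\nabla v\|_{L^q}\|\varphi\|_{L^{2q'}}.
\]
If $u,v,\varphi\in W$ and at least one of them is in $V$, integration by parts gives
\begin{equation}\label{skew}
b(u,v,\varphi)=-b(u,\varphi,v).
\end{equation}
Consequently, for $u\in W$ and $r\in V$,
\begin{equation}\label{flux}
b(u+r,u+r,u+r)=b(u+r,u,u)=b(u,u,u).
\end{equation}
Put
\[
\cA_S(u,\varphi)=\int_\Omega S(x,\ve(u)):\ve(\varphi)\,dx+b(u,u,\varphi).
\]
A field $u\in W$ solves \eqref{ns} with some pressure if and only if
$\cA_S(u,\varphi)=0$ for all $\varphi\in V$. We then call $u$ a solution. By \eqref{green},
its Cauchy force $f$ satisfies $\langle f,\varphi\rangle=\cA_S(u,\varphi)$ for all
$\varphi\in W$.

The definition of $\cW_\theta$ is made so that the first two of the following identities
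hold:
\begin{equation}\label{orth}
(\partial_\theta w,r)=0,\quad(\partial_\theta r,w)=0,\quad(\partial_\theta r,r)=0
\qquad\text{for }w\in\cW_\theta,\ r\in V.
\end{equation}
Let $w\in\cW_\theta$ and $r\in V$. By \eqref{orth}, the field $u=\lambda\theta+w+r$ is a
solution exactly when
\begin{equation}\label{req}
\int_\Omega S(x,\ve(w+r)):\ve(\varphi)\,dx+\lambda(\partial_\theta r,\varphi)
+b(w+r,w+r,\varphi)=0
\end{equation}
for all $\varphi\in V$. In that case its Cauchy force satisfies, for $v\in\cW_\theta$,
\begin{equation}\label{force}
\langle f,v\rangle-\lambda(\partial_\theta w,v)
=\int_\Omega S(x,\ve(w+r)):\ve(v)\,dx+b(w+r,w+r,v).
\end{equation}
The important point is that the unknown large term $\lambda(\partial_\theta r,v)$ is absent
from \eqref{force}.

\begin{lemma}\label{sweep}
Let $\lambda_k\to\infty$. If $r_k$ is bounded in $V$ and $\lambda_k\partial_\theta r_k$ is
bounded in the dual space $V'$, then $r_k\to0$ weakly in $V$ and strongly in
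$L^{2q'}(\Omega)$.
\end{lemma}

\begin{proof}
Let $r\in V$ be the weak limit of a subsequence. Then $(\partial_\theta r,\varphi)=0$ for
all $\varphi\in V$, so $\partial_\theta r=\nabla\pi$ with $\pi\in W^{1,t}(\Omega)$, where
$t=\min(q,2)\in(3/2,2]$. Let $L^t_\sigma$ be the closure in $L^t$ of the smooth compactly
supported solenoidal fields. These fields are dense in $V$ and their class is preserved by
$\partial_\theta$, so $\partial_\theta r\in L^t_\sigma$.

On a bounded Lipschitz domain the Helmholtz decomposition
$L^t=L^t_\sigma\oplus\nabla W^{1,t}$ holds for $3/2\le t\le3$ \cite{FMM,Ge}; for $t=2$ it
is elementary. Hence $\partial_\theta r=0$. The extension of $r$ by zero is thus constant
along $\theta$ and compactly supported, so $r=0$. The strong convergence follows from the
compact embedding.
\end{proof}

The next lemma needs no smallness of $w$. This matters because we want to probe the law
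at all strain rates.

\begin{lemma}\label{exist}
Let $S$ be admissible and $w\in\cW_\theta$. For all sufficiently large $\lambda$, equation
\eqref{req} has a solution $r_\lambda\in V$ with $\|r_\lambda\|$ bounded independently of
$\lambda$.
\end{lemma}

\begin{proof}
Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. Consider the truncated equation
\begin{equation}\label{trunc}
\begin{split}
\int_\Omega S(x,\ve(w+r)):\ve(\varphi)\,dx&+\lambda(\partial_\theta r,\varphi)\\
&+\chi(\|r\|_{L^{2q'}})\,b(w+r,w+r,\varphi)=0,\qquad\varphi\in V.
\end{split}
\end{equation}
The first two terms define a bounded continuous monotone map $V\to V'$. By \eqref{skew},
the third equals $-\chi(\|r\|_{L^{2q'}})b(w+r,\varphi,w+r)$. It therefore maps weakly
convergent sequences in $V$ to strongly convergent sequences in $V'$, and its range is
bounded in $V'$. So the sum is bounded and pseudomonotone.

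For $\varphi=r$ the left side of \eqref{trunc} is at least $c\|r\|^q-C$, by \eqref{adm},
\eqref{orth} and the inequalities of Korn and Young. Here $c,C>0$ do not depend on
$\lambda$. Brezis' theorem \cite{Br,Lions} states that a bounded coercive pseudomonotone
map from a separable reflexive Banach space to its dual is onto. Thus for every
$\lambda\in\R$ equation \eqref{trunc} has a solution $r_\lambda$, and these solutions are
bounded in $V$.

The equation now bounds $\lambda\partial_\theta r_\lambda$ in $V'$. By Lemma~\ref{sweep},
$\|r_\lambda\|_{L^{2q'}}\le1$ for large $\lambda$, and then \eqref{trunc} is \eqref{req}.
\end{proof}

\begin{lemma}\label{limit}
Let $S$ be admissible, $w,v\in\cW_\theta$ and $\lambda_k\to\infty$. Suppose that
$\lambda_k\theta+w+r_k$ are solutions with Cauchy forces $f_k$, and that $r_k$ is bounded
in $V$. Then
\[
\langle f_k,v\rangle-\lambda_k(\partial_\theta w,v)\longrightarrow
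\int_\Omega S(x,\ve(w)):\ve(v)\,dx+b(w,w,v).
\]
\end{lemma}

\begin{proof}
By \eqref{req} and Lemma~\ref{sweep}, $r_k\to0$ weakly in $V$ and strongly in $L^{2q'}$.
Hence $b(w+r_k,w+r_k,v)\to b(w,w,v)$. In view of \eqref{force}, it remains to show that
$\Sigma_k=S(x,\ve(w+r_k))$ tends weakly to $S(x,\ve(w))$ in $L^{q'}$. We use Minty's
argument.

The sequence $\Sigma_k$ is bounded. Let $\Sigma$ be the weak limit of a subsequence. Taking
$\varphi=r_k$ in \eqref{req} gives
\[
\int_\Omega\Sigma_k:\ve(r_k)\,dx=-b(w+r_k,w,r_k)\longrightarrow0.
\]
Thus for every $B\in L^q(\Omega;\Sy)$,
\begin{align*}
0&\le\lim_{k\to\infty}\int_\Omega(\Sigma_k-S(x,B)):(\ve(w+r_k)-B)\,dx\\
&=\int_\Omega(\Sigma-S(x,B)):(\ve(w)-B)\,dx.
\end{align*}
Choose $B=\ve(w)-tE$ with $E\in L^q(\Omega;\Sy)$, divide by $t>0$ and let $t\to0$. We get
$\int_\Omega(\Sigma-S(x,\ve(w))):E\,dx\ge0$ for all $E$, so $\Sigma=S(x,\ve(w))$.
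\end{proof}

Solutions need not be unique. When two laws have the same data, we must therefore check
that the matching solution for the second law is again of the type considered in
Lemma~\ref{limit}. This follows because the dissipated power is a boundary quantity.

\begin{lemma}\label{identity}
Let $S_1,S_2$ be admissible with $C_{S_1}=C_{S_2}$, and put $F=S_1-S_2$. Then
\begin{equation}\label{id}
\int_\Omega F(x,\ve(w)):\ve(v)\,dx=0\qquad\text{for all $|\theta|=1$ and }w,v\in\cW_\theta.
\end{equation}
\end{lemma}

\begin{proof}
For large $\lambda$ let $u^1_\lambda=\lambda\theta+w+r^1_\lambda$ be the solution for $S_1$
given by Lemma~\ref{exist}, with Cauchy force $f_\lambda$. There is a solution
$u^2_\lambda$ for $S_2$ with the same trace and the same Cauchy force. Write
$u^2_\lambda=\lambda\theta+w+r^2_\lambda$ with $r^2_\lambda\in V$. For $j=1,2$,
\[
\int_\Omega S_j(x,\ve(w+r^j_\lambda)):\ve(w+r^j_\lambda)\,dx
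=\langle f_\lambda,u^j_\lambda\rangle-b(u^j_\lambda,u^j_\lambda,u^j_\lambda).
\]
By \eqref{flux} the right side does not depend on $j$. The left side is bounded in
$\lambda$ for $j=1$, hence also for $j=2$. By \eqref{adm} and Korn's inequality,
$r^2_\lambda$ is bounded in $V$. We apply Lemma~\ref{limit} to both families and subtract.
\end{proof}

\section{Global uniqueness of the constitutive law}\label{sec3}

We now show that \eqref{id} forces $F$ to vanish. Throughout this section $F$ is a
difference of admissible laws, extended by zero for $x\notin\Omega$. We only use that $F$
is measurable in $x$, continuous in $A$, bounded when $A$ is bounded, and that $F(x,0)=0$.
We write $a\odot a'=(a\otimes a'+a'\otimes a)/2$ and
$\widehat G(\xi)=\int G(x)e^{-i\xi\cdot x}dx$. The product $A:B$ is extended bilinearly to
complex matrices.

\subsection{The two-dimensional case}

Here the main observation is that the strain rate of a potential flow along a straight
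line can be chosen almost at will.

\begin{lemma}\label{two}
Let $n=2$. If \eqref{id} holds, then $F(x,\cdot)=0$ for almost every $x$.
\end{lemma}

\begin{proof}
Fix an orthonormal basis $\theta,\omega$, write $x=s\theta+t\omega$, and choose $R$ with
$\Omega\subset\{|x|<R\}$. Define a real-linear isomorphism $J:\mathbb C\to\Sy$ by
\[
J(\zeta)=(\re\zeta)(\theta\otimes\theta-\omega\otimes\omega)-2(\im\zeta)\,\theta\odot\omega.
\]
Given a complex polynomial $g$, take a polynomial $P$ with $P''=g$. Then
$w=\nabla\re P(s+it)$ belongs to $\cW_\theta$ and $\ve(w)=J(g(s+it))$. For
$\psi\in C^\infty(\R)$, the field $v=\psi(t)\theta$ belongs to $\cW_\theta$ and
$\ve(v)=\psi'(t)\,\theta\odot\omega$. Since $\psi'$ is arbitrary, \eqref{id} implies that
for almost every $t$
\begin{equation}\label{line}
\int_{-R}^RF\big(s\theta+t\omega,J(\gamma(s))\big):(\theta\odot\omega)\,ds=0,
\end{equation}
where $\gamma(s)=g(s+it)$. One null set of values of $t$ serves for all $g$ with
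coefficients in $\mathbb Q+i\mathbb Q$.

Fix $t$ outside this set. The class of $\gamma:[-R,R]\to\mathbb C$ satisfying \eqref{line}
is closed under bounded pointwise convergence. It therefore contains all complex
polynomials in $s$, then all continuous functions by the Weierstrass theorem, and finally
$\gamma=\zeta\mathbf 1_I$ for every $\zeta\in\mathbb C$ and every interval $I$. As
$F(x,0)=0$, we obtain
\[
\int_IF(s\theta+t\omega,A):(\theta\odot\omega)\,ds=0
\]
for all $I$ and all $A\in\Sy$. Thus $F(\cdot,A):(\theta\odot\omega)=0$ almost everywhere.

The matrices $\theta\odot\omega$ of two bases that differ by the angle $\pi/4$ span $\Sy$.
So $F(\cdot,A)=0$ almost everywhere for each $A$. We conclude by taking $A$ in a countable
dense set and using continuity.
\end{proof}

\subsection{The three-dimensional case}

In $\R^3$ any two plane shear flows are constant along a common direction, so they can be
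paired in \eqref{id}. We need the following algebraic fact.

\begin{lemma}\label{alg}
Let $n=3$ and let $L:\Sy\to\Sy$ be linear. If $L(a\odot\omega):(a'\odot\omega)=0$ whenever
$|\omega|=1$ and $a,a'\perp\omega$, then $L=0$.
\end{lemma}

\begin{proof}
For an orthonormal basis $e_1,e_2,e_3$ put $E_{ij}=e_i\odot e_j$. The hypothesis gives
\[
LE_{12}:E_{12}=LE_{12}:E_{13}=LE_{12}:E_{23}=LE_{23}:E_{13}=0
\]
in every such basis. Differentiate $LE_{12}:E_{13}=0$ along the rotation about $e_2$ with
$\dot e_1=e_3$ and $\dot e_3=-e_1$. The result is
\[
0=LE_{23}:E_{13}+LE_{12}:(E_{33}-E_{11})=LE_{12}:(E_{33}-E_{11}).
\]
Exchanging $e_1$ and $e_2$ gives $LE_{12}:(E_{33}-E_{22})=0$. Hence $LE_{12}$ is orthogonal
to a basis of $\Sy$, and $LE_{12}=0$. So $L$ annihilates $a\odot\omega$ whenever
$a\perp\omega$. These matrices span $\Sy$, because
$E_{ii}-E_{jj}=(e_i+e_j)\odot(e_i-e_j)$.
\end{proof}

\begin{lemma}\label{three}
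Let $n=3$. If \eqref{id} holds, then $F(x,\cdot)=0$ for almost every $x$.
\end{lemma}

\begin{proof}
Fix $A\in\Sy$, a unit vector $\omega$ and $a\perp\omega$. For real
$\psi\in C^\infty(\R)$ and orthogonal vectors $\zeta,y\in\R^3$, consider
\[
w=Ax+\psi(x\cdot\omega)a,\qquad v=e^{-i\zeta\cdot x}y.
\]
There is a unit vector $\theta$ orthogonal to both $\omega$ and $\zeta$. Then
$\partial_\theta w=A\theta$ is constant and $\partial_\theta v=0$. So $w$, $\re v$ and
$\im v$ belong to $\cW_\theta$, and \eqref{id} gives
\[
\int F\big(x,A+\gamma(x\cdot\omega)\,a\odot\omega\big):(y\odot\zeta)\,e^{-i\zeta\cdot x}dx=0
\]
for $\gamma=\psi'$. By dominated convergence this also holds when $\gamma$ is the indicator
function of an interval. Subtracting the case $\gamma=0$, we find for such indicator
functions that
\begin{equation}\label{slab}
\int\gamma(x\cdot\omega)\,G(x):(y\odot\zeta)\,e^{-i\zeta\cdot x}dx=0,
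\end{equation}
where $G(x)=F(x,A+a\odot\omega)-F(x,A)$. This identity is linear in $\gamma$. It therefore
extends to step functions, and then to all continuous complex-valued $\gamma$.

Let $\xi\in\R^3$, $a'\perp\omega$ and $\tau>|\xi|$. In \eqref{slab} take
$\gamma(t)=e^{i\tau t}$ and $\zeta=\xi+\tau\omega$, and let $y=y_\tau$ be the orthogonal
projection of $a'$ onto $\zeta^\perp$. We get
\[
\widehat G(\xi):\big(y_\tau\odot(\omega+\xi/\tau)\big)=0.
\]
As $\tau\to\infty$ we have $y_\tau\to a'$, so $\widehat G(\xi):(a'\odot\omega)=0$ for all
$\xi$. Hence
\begin{equation}\label{incr}
\big(F(x,A+a\odot\omega)-F(x,A)\big):(a'\odot\omega)=0
\end{equation}
for almost every $x$. By separability and continuity, the exceptional set can be chosen
independently of $A,\omega,a,a'$.

Fix $x$ outside this set and let $\widetilde F$ be a mollification of $F(x,\cdot)$ on
$\Sy$. It also satisfies \eqref{incr}. Differentiating in $a$ at $a=0$ shows that
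Lemma~\ref{alg} applies to the derivative of $\widetilde F$ at any point $A$. So every
mollification of $F(x,\cdot)$ is constant, and $F(x,\cdot)=F(x,0)=0$.
\end{proof}

\subsection{Proof of the uniqueness result}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{identity}, the difference $S_1-S_2$ satisfies \eqref{id}. It vanishes by
Lemma~\ref{two} if $n=2$, and by Lemma~\ref{three} if $n=3$.
\end{proof}

\section{Global uniqueness from small and local data}\label{sec4}

From now on $q=2$ and $S=M(x)A$, where $M$ satisfies \eqref{ell}. We write $\cA_M$ for
$\cA_S$, and
\[
Q_M(u,\varphi)=\int_\Omega M\ve(u):\ve(\varphi)\,dx.
\]
Let $X(\Omega)$ be the space of $g\in H^{1/2}(\partial\Omega;\R^n)$ with
$\int_{\partial\Omega}g\cdot\n=0$. The trace map $W\to X(\Omega)$ has a bounded linear
right inverse \cite[Chapter III]{Ga}.

\subsection{Slow flows}

By the Lax-Milgram lemma and \eqref{orth}, for every $w\in W$ and $\lambda\in\R$ the Oseen
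problem
\begin{equation}\label{oseen}
Q_M(w+\rho_\lambda,\varphi)+\lambda(\partial_\theta\rho_\lambda,\varphi)=0,\qquad\varphi\in V,
\end{equation}
has a unique solution $\rho_\lambda\in V$, and $\|\rho_\lambda\|\le C\|w\|$ uniformly in
$\lambda$.

\begin{lemma}\label{well}
There are $\delta,C>0$, depending only on $\Omega$ and $m$, with the following property.
Let $\lambda\in\R$, $w\in W$ and $\|w\|\le\delta$. Suppose that $\lambda=0$ or
$w\in\cW_\theta$. Then there is exactly one solution $\lambda\theta+w+r$ with $r\in V$, and
\[
\|r\|+\|\lambda\partial_\theta r\|_{V'}\le C\|w\|,\qquad\|r-\rho_\lambda\|\le C\|w\|^2.
\]
\end{lemma}

\begin{proof}
In both cases the equation for $r$ is \eqref{req}. If $r$ solves \eqref{req} or
\eqref{trunc}, the choice $\varphi=r$ gives
\[
c\|r\|^2\le C\|w\|\|r\|+|b(w+r,w,r)|\le C\|w\|\|r\|\,(1+\|w\|+\|r\|).
\]
For small $\delta$ this implies $\|r\|\le C\|w\|$ and $\|r\|_{L^4}\le1$. The proof of
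Lemma~\ref{exist} solves \eqref{trunc} for every $\lambda$ and every $w\in W$, so
\eqref{req} has a solution. The bound for $\lambda\partial_\theta r$ is read off from the
equation.

The difference $y$ of two solutions $r,\tilde r$ satisfies
$Q_M(y,y)=-b(y,w+\tilde r,y)\le C\delta\|y\|^2$. So $y=0$ if $\delta$ is small. Finally,
subtracting \eqref{oseen} from \eqref{req} and taking $\varphi=r-\rho_\lambda$ gives the
last estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}{\rm(a)}]
Fix $\theta$ and $w,v\in\cW_\theta$. Let $\rho^j_\lambda$ solve \eqref{oseen} for $M_j$,
and set
\[
\Phi_j(\lambda)=Q_{M_j}(w+\rho^j_\lambda,v).
\]
The operator $V\to V'$ in \eqref{oseen} is affine in $\lambda$ and invertible for every
real $\lambda$. Hence $\Phi_j$ is real analytic on $\R$. By \eqref{force} and
Lemma~\ref{well},
\[
\langle f_{M_j}(\lambda\theta+tw),v\rangle
=t\lambda(\partial_\theta w,v)+t\Phi_j(\lambda)+O(t^2)\qquad\text{as }t\to0.
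\]
When $\lambda$ and $t$ are small, the boundary velocity has norm less than $\eta$, so the
left side does not depend on $j$. It follows that $\Phi_1=\Phi_2$ near $0$, and therefore
on all of $\R$.

By \eqref{oseen} and Lemma~\ref{sweep}, $\rho^j_\lambda\to0$ weakly in $V$ as
$\lambda\to\infty$. Thus $Q_{M_1}(w,v)=Q_{M_2}(w,v)$. This is \eqref{id} for
$F=(M_1-M_2)A$, and Lemmas~\ref{two} and \ref{three} give $M_1=M_2$.
\end{proof}

\subsection{Local data}

Let $W_\Gamma$ consist of the fields in $W$ whose trace is supported in $\Gamma$. The
solutions of the linear Stokes equations in this space form the set
\[
Z_M=\{z\in W_\Gamma:\ Q_M(z,\varphi)=0\ \text{for all }\varphi\in V\},
\]
and $W_\Gamma=Z_M+V$ by the Lax-Milgram lemma. The next lemma uses unique continuation
only outside $D$.

\begin{lemma}\label{runge}
Let $D$ be as in Theorem~\ref{small}{\rm(b)}, and let $M=2\mu_0\,\mathrm{Id}$ in
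$\Omega\setminus\overline D$. Then $\{z|_{\partial D}:z\in Z_M\}$ is dense in $X(D)$.
\end{lemma}

\begin{proof}
Suppose that $\ell\in X(D)'$ annihilates this set. Let $y\in V$ solve
\begin{equation}\label{dual}
Q_M(\varphi,y)=\langle\ell,\varphi|_{\partial D}\rangle
\end{equation}
for all $\varphi\in V$. Both sides vanish for $\varphi\in Z_M$, so \eqref{dual} holds for
all $\varphi\in W_\Gamma$.

Take a ball $B$ centered on $\Gamma$ with $\overline B\cap\partial\Omega\subset\Gamma$ and
$\overline B\cap\overline D=\emptyset$. By \eqref{dual}, the extension of $y$ by zero solves
the Stokes equations with constant viscosity in the connected open set
$(\Omega\setminus\overline D)\cup B$. It is real analytic there and vanishes in
$B\setminus\overline\Omega$. So $y=0$ in $\Omega\setminus\overline D$. Then
$y|_{\partial D}=0$, and the choice $\varphi=y$ in \eqref{dual} gives $y=0$ in $\Omega$.

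Thus $\ell$ annihilates $\varphi|_{\partial D}$ for all $\varphi\in V$. Every element of
$X(D)$ is such a trace, by solenoidal extension in the Lipschitz domains $D$ and
$\Omega\setminus\overline D$. Hence $\ell=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{small}{\rm(b)}]
By Lemma~\ref{well} with $\lambda=0$, applied in $D$, each small $h\in X(D)$ is the trace of
a unique solution in $D$ for $M_j$. Let $\Lambda_j(h)\in X(D)'$ be its Cauchy force. The
equation is quadratic and its linearization at $0$ is invertible. So $\Lambda_j$ is real
analytic near $0$, by the analytic implicit function theorem. By part (a) applied in $D$,
it is enough to prove that $\Lambda_1=\Lambda_2$ near $0$.

Suppose not. Then for some $k\ge1$
\[
\Lambda_1(h)-\Lambda_2(h)=P(h)+O\big(\|h\|_{X(D)}^{k+1}\big),
\]
where $P:X(D)\to X(D)'$ is a nonzero continuous homogeneous polynomial of degree $k$.

Let $z_1\in Z_{M_1}$. For small $t>0$, let $u_j$ be the solution in $\Omega$ for $M_j$ with
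the same trace as $tz_1$. Lemma~\ref{well} gives $\|u_j\|=O(t)$ and
$\|u_1-tz_1\|=O(t^2)$. The equality of the local data means that
\[
\cA_{M_1}(u_1,\varphi)=\cA_{M_2}(u_2,\varphi),\qquad\varphi\in W_\Gamma.
\]
Put $h=u_1|_{\partial D}$. Define $\tilde u\in W$ to be $u_1$ outside $D$, and the solution
for $M_2$ with trace $h$ inside $D$. Then $\|\tilde u\|=O(t)$. Since $M_1=M_2$ outside $D$,
\[
\cA_{M_1}(u_1,\varphi)-\cA_{M_2}(\tilde u,\varphi)
=\langle\Lambda_1(h)-\Lambda_2(h),\varphi|_{\partial D}\rangle.
\]
These two identities show that $y=u_2-\tilde u\in V$ satisfies
\begin{equation}\label{diff}
Q_{M_2}(y,\varphi)=t^k\langle P(z_1|_{\partial D}),\varphi|_{\partial D}\rangle
+O\big((t^{k+1}+t\|y\|)\|\varphi\|\big)
\end{equation}
for $\varphi\in W_\Gamma$. Taking $\varphi=y$ gives $\|y\|=O(t^k)$.

Next take $\varphi=z_2\in Z_{M_2^T}$, where $M_2^T(x)$ is the transpose of $M_2(x)$ on $\Sy$.
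The left side of \eqref{diff} vanishes. Dividing by $t^k$ and letting $t\to0$, we find
$\langle P(z_1|_{\partial D}),z_2|_{\partial D}\rangle=0$. Lemma~\ref{runge}, applied to
$M_1$ and $M_2^T$, now gives $P=0$. This is a contradiction.
\end{proof}

\section{Reconstruction and stability of the viscosity}\label{sec5}

The reconstruction formula is a special case of Lemma~\ref{limit}.

\begin{proof}[Proof of Theorem~\ref{stab}{\rm(a)}]
Take $w=t(x\cdot\omega)\theta$, with $t$ so small that $\|w\|\le\delta$, and
$v=e^{-i\xi\cdot x}\theta$. Both fields are solenoidal and constant along $\theta$, and
$(w\cdot\nabla)w=0$. By Lemmas~\ref{well} and \ref{limit}, the limit in \eqref{rec} equals
\[
\int_\Omega2\mu\,\ve(w):\ve(v)\,dx
=-2it|\xi|\,|\theta\odot\omega|^2\int_\Omega\mu\,e^{-i\xi\cdot x}dx.
\]
Since $|\theta\odot\omega|^2=1/2$, this is the assertion.
\end{proof}

In the rest of the section we make the assumptions of Theorem~\ref{stab}(b), and constants
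depend only on $\Omega,m,s,K$. We first give a rate for Lemma~\ref{limit}.

\begin{lemma}\label{rate}
Let $M$ be $M_1$ or $M_2$, and let $w,v\in\cW_\theta$, $\|w\|\le\delta$ and $\lambda\ge1$.
Then $f=f_M(\lambda\theta+w)$ satisfies
\[
\big|\langle f,v\rangle-\lambda(\partial_\theta w,v)-b(w,w,v)-Q_M(w,v)\big|
\le C\lambda^{-s/8}\|w\|\,\|v\|_{C^2(\overline\Omega)}.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection of $L^2$ onto $L^2_\sigma$, and let $T=-\Pi\Delta$ be
the Dirichlet Stokes operator on $L^2_\sigma$. As $\partial\Omega$ is smooth, $\Pi$ is
bounded on $H^1(\Omega)$ \cite[Chapter I]{T}. The domain of $T^{1/2}$ is $V$, and the domain
of $T^{1/8}$ is $L^2_\sigma\cap H^{1/4}(\Omega)$, with equivalent norms \cite{FM}.

For $r\in V$ we have $\partial_\theta r\in L^2_\sigma$. Integration by parts and
interpolation give
\begin{align*}
\|r\|_{L^2}^2&=-2\big(\partial_\theta r,(x\cdot\theta)r\big)
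=-2\big(T^{-1/8}\partial_\theta r,\,T^{1/8}\Pi((x\cdot\theta)r)\big)\\
&\le C\|T^{-1/2}\partial_\theta r\|_{L^2}^{1/4}\,\|\partial_\theta r\|_{L^2}^{3/4}\,\|r\|
\le C\|\partial_\theta r\|_{V'}^{1/4}\|r\|^{7/4}.
\end{align*}
Hence the remainder $r$ of Lemma~\ref{well}, extended by zero, satisfies
\[
\|r\|_{L^2}\le C\lambda^{-1/8}\|w\|,\qquad\|r\|_{H^{1-s}(\R^n)}\le C\lambda^{-s/8}\|w\|.
\]

By \eqref{force} and \eqref{skew}, the quantity to be estimated is
\[
Q_M(r,v)+b(r,w,v)-b(w+r,v,r).
\]
The last two terms are bounded by $C\|r\|_{L^2}\|v\|_{C^1(\overline\Omega)}$. Since $s<1/2$,
extension by zero is bounded from $H^s(\Omega)$ to $H^s(\R^n)$. Therefore
\begin{align*}
|Q_M(r,v)|&\le C\|\ve(r)\|_{H^{-s}(\R^n)}\|M^T\ve(v)\|_{H^s(\Omega)}\\
&\le C\|r\|_{H^{1-s}(\R^n)}\|v\|_{C^2(\overline\Omega)},
\end{align*}
and the lemma follows.
\end{proof}

The next lemma is a quantitative form of Section~\ref{sec3} for linear laws.

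\begin{lemma}\label{lin}
Let $N=M_1-M_2$, extended by zero to $\R^n$. Suppose that
\begin{equation}\label{approx}
\Big|\int_\Omega N\ve(w):\ve(v)\,dx\Big|\le\kappa\|w\|\,\|v\|_{C^2(\overline\Omega)}
\end{equation}
for all $\theta$ and all $w,v\in\cW_\theta$. Then $\|N\|_{H^{-5}(\R^n)}\le C\kappa$.
\end{lemma}

\begin{proof}
By bilinearity, \eqref{approx} holds with $C\kappa$ in place of $\kappa$ for complex fields
whose real and imaginary parts are in $\cW_\theta$.

Let $n=3$. By Lemma~\ref{alg}, the supremum of $|L(a\odot\omega):(a'\odot\omega)|$ over unit
vectors $\omega$ and $a,a'\perp\omega$ is a norm on the linear maps $L$ of the
complexification of $\Sy$. Given such vectors and $\xi\in\R^3$, let $\tau\ge2(1+|\xi|)$ and
$\zeta=\xi+\tau\omega$. Let $y$ be the projection of $a'$ onto $\zeta^\perp$, and choose
$\theta$ orthogonal to $\omega$ and $\zeta$. With $w=e^{i\tau\omega\cdot x}a$ and
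$v=e^{-i\zeta\cdot x}y$, inequality \eqref{approx} gives
\[
\tau^2\big|\widehat N(\xi)(a\odot\omega):(y\odot\zeta/\tau)\big|\le C\kappa\tau^3.
\]
We have $|y\odot\zeta/\tau-a'\odot\omega|\le C|\xi|/\tau$. Taking the supremum, we obtain
\[
|\widehat N(\xi)|\le C\kappa\tau+C\frac{|\xi|}{\tau}|\widehat N(\xi)|.
\]
If $\tau$ is a large fixed multiple of $1+|\xi|$, the last term can be absorbed. So
$|\widehat N(\xi)|\le C\kappa(1+|\xi|)$, which proves the lemma for $n=3$.

Let $n=2$ and $z=x_1+ix_2$. Identify $A\in\Sy$ with $A_{11}+iA_{12}\in\mathbb C$. Then
$NA=\alpha A+\beta\overline A$ with bounded complex functions $\alpha,\beta$ supported in
$\overline\Omega$. For an $\Sy$-valued field $\Sigma$, this identification gives
$\curl\diver\Sigma=4\im\partial_z^2\Sigma$.

Let $g$ be one of $1,z,z^2,i,iz,iz^2$, and take $w=\nabla\re P$ with $P''=g$. Then $w$
belongs to every $\cW_\theta$, and $\Sigma=N\ve(w)=\alpha\overline g+\beta g$. Apply
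\eqref{approx} with $v=e^{-i\xi\cdot x}\xi^\perp$, where $\xi^\perp=(-\xi_2,\xi_1)$. We get
\[
|\widehat\Sigma(\xi):(\xi^\perp\odot\xi)|\le C\kappa(1+|\xi|)^3,
\]
and hence $\|\curl\diver\Sigma\|_{H^{-5}}\le C\kappa$. On the other hand,
\[
\im\partial_z^2\Sigma=\im\mathcal Lg,\qquad\text{where}\quad
\mathcal Lg=\partial_z^2(\beta g)-(\partial_{\overline z}^2\overline\alpha)g.
\]
The operator $\mathcal L$ is complex linear, so $\|\mathcal Lg\|_{H^{-5}}\le C\kappa$ for
$g=1,z,z^2$. Leibniz' rule shows that
\[
2\beta=\mathcal L(z^2)-2z\,\mathcal L(z)+z^2\mathcal L(1),\qquad
\partial_{\overline z}^2\overline\alpha=\partial_z^2\beta-\mathcal L(1).
\]
All these distributions are supported in $\overline\Omega$. Hence
$\|\beta\|_{H^{-5}}\le C\kappa$ and
$\|\partial_{\overline z}^2\overline\alpha\|_{H^{-7}}\le C\kappa$. The operator
$\partial_{\overline z}^2$ is elliptic, and it is injective on compactly supported
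distributions. The elliptic estimate and Rellich's theorem therefore give
$\|\alpha\|_{H^{-5}}\le C\|\partial_{\overline z}^2\overline\alpha\|_{H^{-7}}\le C\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stab}{\rm(b)}]
Apply Lemma~\ref{rate} to $M_1$ and $M_2$ with $\|w\|=\delta$, and subtract. By homogeneity
in $w$, we obtain \eqref{approx} with
\[
\kappa=C\big(d_\lambda(M_1,M_2)+\lambda^{-s/8}\big).
\]
Lemma~\ref{lin} gives $\|N\|_{H^{-5}(\R^n)}\le C\kappa$, while $\|N\|_{H^s(\R^n)}\le CK$.
Estimate \eqref{holder} now follows from the interpolation inequality
\[
\|N\|_{L^2}\le\|N\|_{H^{-5}}^{s/(s+5)}\|N\|_{H^s}^{5/(s+5)}.\qedhere
\]
\end{proof}

\end{document}
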